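\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage{amssymb,amsfonts,amsmath,mathrsfs}
\newcommand{\ep}{\varepsilon}
\newcommand{\LL}{\mathscr{L}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\PP}{\mathscr{P}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\hgt}{ht}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\begin{document}
\title{On the mass equidistribution of Maass newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove unconditionally that the mass of a Hecke--Maass newform of squarefree level $q$ and spectral parameter $t$ equidistributes on the modular surface as $q(2+|t|)\to\infty$, with a saving of a power of the logarithm. For $q=1$ this gives a rate of convergence in the mass equidistribution theorem of Lindenstrauss and Soundararajan. For bounded $t$ it answers a question of Nelson. The main step is a bound for shifted convolution sums in which the large sieve takes the place of the Ramanujan conjecture.
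\end{abstract}
\maketitle

\section{Introduction}

A basic problem in the theory of automorphic forms is to decide how the mass of a newform is distributed when its conductor is large. We consider this problem for Maass forms.

Let $\Gamma=SL_2(\mathbb{Z})$ and $\XX=\Gamma\backslash\mathbb{H}$, and let $\mu$ be the probability measure $(3/\pi)y^{-2}dx\,dy$ on $\XX$. Let $f$ be a Hecke--Maass cuspidal newform of weight zero, trivial character and squarefree level $q\ge1$, with eigenvalue $1/4+t^2$. Define a probability measure $\mu_f$ on $\XX$ by
\[
\mu_f(\phi)=\frac{1}{\|f\|^2}\int_{\Gamma_0(q)\backslash\mathbb{H}}\phi|f|^2\frac{dx\,dy}{y^2},
\qquad
\|f\|^2=\int_{\Gamma_0(q)\backslash\mathbb{H}}|f|^2\frac{dx\,dy}{y^2}.
\]

Rudnick and Sarnak \cite{RS} conjectured that $\mu_f\to\mu$ when $q=1$ and $t\to\infty$. Lindenstrauss \cite{L} proved this up to a possible escape of mass, which Soundararajan \cite{S2} then excluded. The proof uses measure rigidity and gives no rate of convergence. Rates are known under subconvexity or Lindel\"of hypotheses (see \cite{W,BHMWW,Hu}).

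For holomorphic forms, Holowinsky and Soundararajan \cite{HS} obtained a logarithmic rate in the weight aspect by combining a sieve bound \cite{Ho} with weak subconvexity \cite{S1}. The level aspect, conjectured by Kowalski, Michel and VanderKam \cite{KMV}, was settled by Nelson \cite{N} for squarefree levels and by Nelson, Pitale and Saha \cite{NPS} in general. These arguments depend on Deligne's bound. Nelson \cite[Remark 1.7]{N} asked whether Maass newforms of large level equidistribute, and both he and the authors of \cite{HS} point to the Ramanujan conjecture as the obstacle. Soundararajan and Thorner \cite{ST} have since proved a weak subconvexity bound, with a much smaller exponent, which does not need that conjecture.

Here we remove the Ramanujan conjecture from the sieve half of the argument. Write $\|\phi\|_A$ for the supremum on $\mathbb{H}$ of the hyperbolic covariant derivatives of $\phi$ of orders $0,1,\ldots,A$.

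\begin{theorem}
There are absolute constants $c>0$ and $A\in\mathbb{N}$ such that
\[
\mu_f(\phi)-\mu(\phi)\ll\|\phi\|_A\big(\log q(2+|t|)\big)^{-c}
\]
for every $f$ as above and every smooth function $\phi$ on $\XX$. The implied constant is absolute.
\end{theorem}

\begin{corollary}
If $\mathscr{B}$ is the image in $\XX$ of a hyperbolic disc of radius at most $1$, then
\[
\mu_f(\mathscr{B})-\mu(\mathscr{B})\ll\big(\log q(2+|t|)\big)^{-c/(A+1)},
\]
uniformly in $\mathscr{B}$.
\end{corollary}

To deduce the corollary, change the radius by $\pm\ep$ and convolve the two resulting characteristic functions with a smooth radial probability kernel of radius $\ep$. This gives a majorant and a minorant $\phi^{\pm}$ for $\mathscr{B}$, with $\|\phi^\pm\|_A\ll\ep^{-A}$ and $\mu(\phi^+-\phi^-)\ll\ep$. The result follows on optimising $\ep$.

Our value of $c$ is very small, and we do not treat the microlocal lift of $\mu_f$. Throughout the paper we put
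\[
\tau=2+|t|,\quad Q=q\tau,\quad \LL=\log Q,\quad \ell=\log\LL,\quad L=L(1,\ad f).
\]
We may suppose that $Q$ is large, the theorem being trivial otherwise.

\section{The setup}

The framework of this section is that of \cite{HS} and \cite{N}. We normalise $f$ so that
\[
f(z)=y^{1/2}\sum_{n\ne0}\lambda(n)K_{it}(2\pi|n|y)e(nx),\qquad\lambda(1)=1.
\]
Then $\lambda$ is real and multiplicative, $\lambda(-n)=\pm\lambda(n)$, and $\lambda(p^j)^2=p^{-j}$ for $p\mid q$. By Kim and Sarnak \cite{K} we have $|\mathrm{Im}\,t|\le7/64$, and the Satake parameters at $p$ have modulus at most $p^{7/64}$. In particular $\lambda(n)^2\ll|n|^{1/4}$.

Since $q$ is squarefree, any self-twist of $f$ or of $\ad f$ is unramified at every prime, and hence trivial. Thus $\ad f$ and $\sym^3f$ are cuspidal \cite{GJ,KS}.

Let $F(z)$ be the sum of $|f(\gamma z)|^2$ over $\gamma\in\Gamma_0(q)\backslash\Gamma$, so that $d\mu_f=\|f\|^{-2}Fy^{-2}dx\,dy$. The Atkin--Lehner involutions preserve $|f|$ and permute the cusps transitively, whence
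\[
F(z)=\sum_{d\mid q}\ \sum_{j\,(\mathrm{mod}\ d)}\Big|f\Big(\frac{z+j}{d}\Big)\Big|^2.
\]
The coefficient of $e(hx)$ in $F$ is therefore
\begin{equation}\label{Fh}
F_h(y)=y\sum_{d\mid q}\sum_{n\ne0,-dh}\lambda(n)\lambda(n+dh)
K_{it}\Big(\frac{2\pi|n|y}{d}\Big)K_{it}\Big(\frac{2\pi|n+dh|y}{d}\Big).
\end{equation}
In particular $F_0(y)=2y\sum_{N\ge1}b(N)K_{it}(2\pi Ny/q)^2$, where
\[
b(N)=\sum_{k\mid(N,q)}\lambda(N/k)^2,\qquad
\sum_{N=1}^\infty\frac{b(N)}{N^s}=\frac{\zeta(s)L(s,\ad f)}{\zeta(2s)}.
\]
Note that $b$ is multiplicative and that $b(N)\ge\lambda(N)^2$.

We also put
\[
G(s)=\int_0^\infty K_{it}(y)^2y^{s-1}dy
=2^{s-3}\frac{\Gamma(s/2)^2\Gamma(s/2+it)\Gamma(s/2-it)}{\Gamma(s)}.
\]
On any fixed line $\mathrm{Re}\,s=\sigma\ge1/4$, Stirling's formula gives
\begin{equation}\label{G}
\cosh(\pi t)G(s)\ll\tau^{\sigma-1}(1+|s|)^{O(1)}.
\end{equation}
Unfolding the Eisenstein series $E(z,s)$ for $\Gamma$, and then taking the residue at $s=1$, we find that
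\begin{equation}\label{RS}
\|f\|^2\mu_f(E(\cdot,s))=2\Big(\frac{q}{2\pi}\Big)^sG(s)\frac{\zeta(s)L(s,\ad f)}{\zeta(2s)},
\qquad\|f\|^2=\frac{qL}{2\cosh\pi t}.
\end{equation}

Let $\hgt(z)=\max_{\gamma\in\Gamma}\mathrm{Im}\,\gamma z$. We shall use the standard bounds
\begin{equation}\label{E}
E(z,\tfrac12+ir)\ll\hgt(z)^{1/2}(1+|r|)^{O(1)}
\end{equation}
and (see \cite[Lemma 2.10]{I})
\begin{equation}\label{cover}
\#\{\gamma\in\Gamma_\infty\backslash\Gamma:\mathrm{Im}\,\gamma z>y_0\}\ll1+y_0^{-1}.
\end{equation}

Our first lemma is a direct consequence of known results.

\begin{lemma}
There is an absolute constant $\delta\in(0,1/4)$ such that, for a suitable absolute $A$, we have
\[
\mu_f(\phi)-\mu(\phi)\ll\|\phi\|_A\,L^{-1}\LL^{-2\delta}.
\]
\end{lemma}

\begin{proof}
Let $u$ be an $L^2$-normalised Hecke--Maass cusp form on $\XX$, with parameter $t_u$. If $u$ is odd then $\mu_f(u)=0$. If $u$ is even, Ichino's formula \cite{Ic} reads
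\[
|\mu_f(u)|^2=\frac{c_0}{q}\,
\frac{\Lambda(\frac12,u)\Lambda(\frac12,\ad f\times u)}{\Lambda(1,\ad u)\Lambda(1,\ad f)^2}.
\]
Here $c_0$ is absolute, and $\Lambda$ includes the gamma factors but no power of the conductor. The local integral at infinity is evaluated by Watson \cite{W}. Those at $p\mid q$, which do not depend on the archimedean type of $f$, are evaluated by Nelson \cite[Section 4]{N}. By Stirling's formula, convexity for $L(\frac12,u)$ and the lower bound \cite{GHL} for $L(1,\ad u)$, we obtain
\[
|\mu_f(u)|^2\ll t_u^{O(1)}Q^{-1}L^{-2}|L(\tfrac12,\ad f\times u)|.
\]
Similarly \eqref{G} and \eqref{RS} give
\[
\mu_f(E(\cdot,\tfrac12+ir))\ll(1+|r|)^{O(1)}Q^{-1/2}L^{-1}|L(\tfrac12+ir,\ad f)|.
\]

Soundararajan and Thorner \cite{ST} prove that a standard or Rankin--Selberg $L$-function of unitary cuspidal representations over $\mathbb{Q}$, with analytic conductor $C$, satisfies
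\[
L(\tfrac12)\ll|L(\tfrac32)|^2C^{1/4}(\log C)^{-\delta_0}.
\]
The exponent $\delta_0>0$ and the implied constant depend only on the degree. We apply this to $\ad f\times u$, for which $C\ll Q^4t_u^{O(1)}$, and to $\ad f\otimes|\det|^{ir}$, for which $C\ll Q^2(1+|r|)^3$. In both cases $L(\frac32)\ll1$, since $3\cdot\frac7{64}<\frac12$.

The lemma now follows from the spectral expansion of $\phi$. Indeed, repeated use of the Laplacian shows that its coefficients decay faster than any given power of $t_u$ or $r$ once $A$ is large enough.
\end{proof}

Lemma 1 proves the theorem if $L\ge\LL^{-\delta}$. For the rest of the paper we therefore assume that
\begin{equation}\label{small}
L\le\LL^{-\delta}.
\end{equation}
The next lemma contains our substitute for the Ramanujan bound.

\begin{lemma}
We have
\begin{equation}\label{euler}
\prod_{p\le Q^3}\sum_{j\ge0}\frac{b(p^j)}{p^j}\ll L\LL,\qquad
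\sum_{p\le Q^3}\frac{\lambda(p)^2}{p}\le(1-\delta)\ell+O(1),
\end{equation}
and
\begin{equation}\label{six}
\sum_{p\le Q^3}\frac{\lambda(p)^6\log p}{p}\ll\LL.
\end{equation}
In particular $L\gg\LL^{-1}$.
\end{lemma}

\begin{proof}
Put $Z(s)=\zeta(s)L(s,\ad f)$ and $\log Z(s)=\sum\nu(n)n^{-s}$. Then $\nu(n)\ge0$ and $\nu(p)=b(p)$. For $1\le\sigma\le2$, Hadamard's factorisation gives
\[
\frac{L'}{L}(\sigma,\ad f)=H(\sigma)+O(\LL),\qquad
H(\sigma)=\sum_\rho\mathrm{Re}\frac1{\sigma-\rho},
\]
where $\rho$ runs over the non-trivial zeros. Hence
\begin{equation}\label{had}
-\frac{Z'}{Z}(\sigma)+H(\sigma)=\frac1{\sigma-1}+O(\LL)\qquad(1<\sigma\le2).
\end{equation}
Both terms on the left are non-negative, so both are $O(\LL)$ at $\sigma_0=1+1/\LL$.

Every zero satisfies $|1-\rho|\gg1/\LL$. For real zeros this is the theorem of Goldfeld, Hoffstein and Lieman \cite{GHL}. Non-real zeros occur in conjugate pairs, and a pair within $\ep^2/\LL$ of $1$ would contradict \eqref{had} at $\sigma=1+\ep/\LL$, for a small constant $\ep$. It follows that $H(\sigma)\ll H(\sigma_0)\ll\LL$ for $1\le\sigma\le\sigma_0$. Thus $Z(\sigma_0)\ll L\LL$.

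For $n\le Q^3$ we have $n^{-1}-n^{-\sigma_0}\ll\LL^{-1}n^{-\sigma_0}\log n$, whence
\[
\sum_{n\le Q^3}\frac{\nu(n)}{n}\le\log Z(\sigma_0)+O\Big(\LL^{-1}\Big|\frac{Z'}{Z}(\sigma_0)\Big|\Big)
\le\log(L\LL)+O(1).
\]
The sum of $\nu(p^j)p^{-j}$ over all $p$ and all $j\ge2$ is $O(1)$, by the Kim--Sarnak bound. In view of \eqref{small} this proves \eqref{euler}.

The analogue of \eqref{had} holds with $Z(s)$ replaced by $L(s,\sym^3f\times\sym^3f)$. This has conductor $Q^{O(1)}$ and a simple pole at $1$, and its logarithm has non-negative coefficients. We deduce that $\sum_{p\nmid q}\lambda(p^3)^2p^{-\sigma_0}\log p\ll\LL$. Since $\lambda(p)^6\ll1+\lambda(p^3)^2$, we obtain \eqref{six}.
\end{proof}

It follows from \eqref{small} and \eqref{euler} that $\sum_{N\le Q^3}2^{\omega(N)}b(N)/N\ll\LL^2$, whence
\begin{equation}\label{omega}
\sum_{\substack{N\le x\\ \omega(N)>20\ell}}b(N)\ll x\LL^{-10}\qquad(x\le Q^3).
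\end{equation}
Next we bound $M(x)=\sum_{N\le x}b(N)$. For $x<Q$ we use the idea behind Soundararajan's treatment \cite{S2} of the escape of mass, which is simpler here because of \eqref{omega}.

\begin{lemma}
For all $x>0$ we have $M(x)\ll\ell L(x+x^{1/3}Q^{2/3})$.
\end{lemma}

\begin{proof}
By \eqref{cover} we have $\int_{y_0}^\infty F_0(y)y^{-2}dy\ll(1+y_0^{-1})\|f\|^2$. We take $y_0=Q/(4\pi x)$ and use the bound
\[
\cosh(\pi t)\int_{\tau/2}^\infty K_{it}(y)^2\frac{dy}{y}\gg\tau^{-1},
\]
as in the proof of \cite[Theorem 3.2]{I}. With \eqref{RS} this gives $M(x)\ll L(x+Q)$.

It remains to consider $x=Q/T$ with $T>1$, where we must show that $M(x)\ll\ell LQT^{-1/3}$. If $\pi(\sqrt T)\le40\ell$ then $T^{1/3}\ll\ell$, and the bound just proved suffices.

Otherwise choose, for each prime $p\le\sqrt T$, a number $r_p\in\{p,p^2\}$ with $b(r_p)\ge1/4$. This is possible because $b(p)\ge1$ for $p\mid q$, while $\lambda(p^2)=\lambda(p)^2-1$ for $p\nmid q$. If $N\le x$ and $\omega(N)\le20\ell$, then at least half of these primes do not divide $N$. For such primes we have $Nr_p\le Q$ and $b(Nr_p)\ge b(N)/4$. Each integer arises as $Nr_p$ in at most $20\ell+1$ ways. Hence, by \eqref{omega},
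\[
M(x)\ll\frac{\ell M(Q)}{\pi(\sqrt T)}+x\LL^{-10}\ll\ell LQT^{-1/3}.\qedhere
\]
\end{proof}

Holowinsky \cite{Ho} estimates the shifted sums in \eqref{Fh} by separating the small prime factors of $n$ and $n+dh$, and bounding $\lambda$ pointwise on the cofactors. No adequate pointwise bound is known for Maass forms. In Section 3 we prove the following estimate by a different route.

\begin{lemma}
Assume \eqref{small}. There is an absolute constant $c_1\in(0,1)$ such that
\[
\sum_{\substack{n\in\mathbb{Z}\\0<|n|,|n+a|\le x}}|\lambda(n)\lambda(n+a)|
\ll\LL^{-c_1}\Big(xL+\sum_{1\le n\le2x}\lambda(n)^2\Big),
\]
uniformly for $Q^{1/2}\le x\le Q^2$ and for integers $a\ne0$.
\end{lemma}

We now show how the theorem follows. Fix a smooth $g\ge0$, supported in $[1/2,4]$ and positive on $[1,2]$, with $\int g(y)y^{-2}dy=\pi/3$. Put
\[
I_h(Y)=\|f\|^{-2}\int_0^\infty g(Yy)|F_h(y)|\frac{dy}{y^2},\qquad
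w(\xi)=\min(\xi^{-1/8},\xi^{-2}).
\]
By Mellin inversion, and \eqref{G} with $\sigma=1/4$ and $\sigma=4$, we have
\[
\cosh(\pi t)\int_0^\infty g(y)K_{it}(2\pi\xi y)^2\frac{dy}{y}\ll\tau^{-1}w(\xi/\tau)^2.
\]
Thus \eqref{Fh}, \eqref{RS} and Cauchy's inequality yield
\begin{equation}\label{Ih}
I_h(Y)\ll\frac1{QL}\sum_{d\mid q}\sum_{n\ne0,-dh}|\lambda(n)\lambda(n+dh)|\,
w\Big(\frac{|n|}{d\tau Y}\Big)w\Big(\frac{|n+dh|}{d\tau Y}\Big).
\end{equation}
Moreover, Lemma 3 and a dyadic subdivision show that
\begin{equation}\label{tail}
\sum_{N/(QY)\notin(1/W,W)}b(N)\,w\Big(\frac N{QY}\Big)^2\ll\ell LQ(Y+Y^{1/3})W^{-1/12}
\end{equation}
for any $Y>0$ and $W\ge1$. Taking $W=1$ we see that $I_0(Y)\ll\ell Y^{1/3}$ for $Y\le1$. On summing over $Y=2^{-j}/T$ we obtain
\begin{equation}\label{cusp}
\mu_f\{z:\hgt(z)>T\}\ll\ell T^{-1/3}\qquad(T\ge1).
\end{equation}

Now let $h\ne0$ and $1\le Y\le\LL$, and take $W=\LL^{c_1/2}$. By Cauchy's inequality and \eqref{tail}, the terms of \eqref{Ih} in which either argument of $w$ lies outside $(1/W,W)$ contribute $O(\ell YW^{-1/24})$. In the other terms the product of the weights is at most $W^{1/4}$.

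For each $d$ with $d\tau YW\ge Q^{1/2}$ we apply Lemma 4, with $x=d\tau YW$ and $a=dh$. The resulting bounds add up to
\[
\ll\LL^{-c_1}\Big(LQYW\sum_{k\mid q}\frac1k+M(2QYW)\Big)\ll\LL^{-c_1}\ell LQYW.
\]
For each remaining $d$ the shifted sum is $O(Q^{1/2}L\LL)$, by Cauchy's inequality and \eqref{euler}. This is negligible, since $q$ has $O(Q^{1/4})$ divisors. We conclude that
\begin{equation}\label{off}
I_h(Y)\ll\ell Y\big(W^{-1/24}+W^{5/4}\LL^{-c_1}\big)\ll Y\LL^{-c_2},\qquad c_2=c_1/50,
\end{equation}
uniformly for $h\ne0$.

We next use Holowinsky's unfolding device \cite{Ho}. Take $Y=\LL^{c_2/2}$ and $T=Y^{1/2}$, and set
\[
E_Y(z)=\sum_{\gamma\in\Gamma_\infty\backslash\Gamma}g(Y\,\mathrm{Im}\,\gamma z),\qquad\kappa=Y^{-1}\mu_f(E_Y).
\]
By \eqref{cover} we have $\kappa\ll1$. By Mellin inversion and \eqref{E} we have $E_Y(z)=Y+O(\sqrt{Y\hgt(z)})$.

Suppose that $\|\phi\|_A\ll1$ and that $\phi$ vanishes for $\hgt(z)>T$. Let $\phi_h(y)$ be the coefficient of $e(hx)$ in $\phi$. The spectral expansion and \eqref{E} give $\phi_0(y)=\mu(\phi)+O(y^{1/2})$, while partial integration gives $\phi_h(y)\ll(1+|h|y)^{-2}$. Hence, by \eqref{off},
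\begin{align*}
Y\mu_f(\phi)+O(\sqrt{YT})=\mu_f(\phi E_Y)
&=\|f\|^{-2}\sum_h\int_0^\infty g(Yy)\phi_{-h}(y)F_h(y)\frac{dy}{y^2}\\
&=\kappa Y\big(\mu(\phi)+O(Y^{-1/2})\big)+O(Y^2\LL^{-c_2}).
\end{align*}
It follows that
\begin{equation}\label{kappa}
\mu_f(\phi)=\kappa\mu(\phi)+O(Y^{-1/4}).
\end{equation}

To determine $\kappa$, let $\psi$ be a smooth function of $\hgt(z)/T$ which equals $1$ for $\hgt(z)\le T/2$ and vanishes for $\hgt(z)\ge T$. We can arrange that $\|\psi\|_A\ll1$. Then \eqref{cusp} and \eqref{kappa}, with $\phi=\psi$, give $\kappa=1+O(\ell Y^{-1/6})$.

Finally, for any $\phi$ with $\|\phi\|_A\le1$, we apply \eqref{kappa} to $\phi\psi$ and \eqref{cusp} to $\phi(1-\psi)$. This gives
\[
\mu_f(\phi)-\mu(\phi)\ll\ell Y^{-1/6}\ll\LL^{-c_2/13},
\]
and the theorem follows with $c=\min(\delta,c_2/13)$.

\section{Proof of Lemma 4}

We may assume that $|a|\le2x$, since otherwise the sum is empty. By the \emph{mass} of a set of integers we mean the sum of $\lambda(n)^2$ over its elements with $0<|n|\le x$. We write
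\[
\Sigma=xL+\sum_{1\le n\le2x}\lambda(n)^2.
\]

The saving comes, as in Elliott, Moreno and Shahidi \cite{EMS} and in \cite{Ho}, from primes at which $|\lambda(p)|$ is not close to $1$. We shall see that \eqref{small} forces nearly all the mass onto integers with unusually few prime factors of certain types. On the other hand, if $n$ is chosen with weight $\lambda(n)^2$ and has a prime factor of moderate size, then $n+a$ almost always has the usual number of such factors. This second fact needs only the bilinear structure of $\lambda(n)^2$, and it tolerates coefficients as large as $\exp(O(\ell^2))$.

\subsection{Initial reductions}

Put $D=\exp(\ell^3)$. We call a non-zero integer $n$ \emph{regular} if
\begin{enumerate}
\item[(i)] $\omega(n)\le20\ell$;
\item[(ii)] $\lambda(p)^2\le\LL^{10}$ whenever $p\,\|\,n$;
\item[(iii)] $p^j\le\LL^{50}$ whenever $p^j\,\|\,n$ and $j\ge2$.
\end{enumerate}
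For regular $n$ we have
\begin{equation}\label{B}
\lambda(n)^2\le B:=\exp(300\ell^2),
\end{equation}
and no prime $p>D$ divides $n$ more than once.

The integers violating (i) have mass $O(x\LL^{-10})$, by \eqref{omega}. By \eqref{euler}, those with $p^j\,\|\,n$ have mass $O(x\LL\lambda(p^j)^2p^{-j})$. We also have
\[
\sum_{\substack{p\le x\\ \lambda(p)^2>\LL^{10}}}\frac{\lambda(p)^2}{p}\ll\LL^{-19},\qquad
\sum_{\substack{j\ge2\\p^j>\LL^{50}}}\frac{\lambda(p^j)^2}{p^j}
\ll\sum_{\substack{j\ge2\\p^j>\LL^{50}}}p^{-3j/4}\ll\LL^{-12},
\]
the first bound coming from \eqref{six}. Thus the irregular integers have mass $O(x\LL^{-10})$.

A regular integer with no prime factor exceeding $D$ has modulus at most $D^{20\ell}=Q^{o(1)}$. Let $\mathscr{E}_1$ consist of these integers together with the irregular ones. Since $L\gg\LL^{-1}$, we conclude that
\begin{equation}\label{E1}
\mathrm{mass}(\mathscr{E}_1)\ll\LL^{-9}\Sigma.
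\end{equation}

We next deal with pairs which have no bilinear structure. Let $\mathscr{E}_2$ be the set of $n\notin\mathscr{E}_1$ for which neither $n$ nor $n+a$ has a prime factor in $(D,x/D]$. Such an $n$ has the form $\pm dp$, with $d<D$ and $x/D<p\le x/d$.

Fix $d$ and the sign. Then $p$ avoids two residue classes modulo each prime in $(D,x^{1/4}]$ which does not divide $a$. Since $a$ has $O(\LL)$ prime factors, an upper bound sieve shows that the number of possible $p$ is
\[
\ll\frac xd\Big(\frac{\log D}{\LL}\Big)^2=\frac xd\,\ell^6\LL^{-2}.
\]
Moreover \eqref{six} implies that $\sum_{p\le x/d}\lambda(p)^6\ll x/d$. By H\"older's inequality and \eqref{euler} we therefore have
\begin{equation}\label{E2}
\mathrm{mass}(\mathscr{E}_2)\ll\sum_{d<D}\lambda(d)^2\,\frac xd\,\ell^4\LL^{-4/3}
\ll\ell^4\LL^{-1/3}\Sigma.
\end{equation}

\subsection{Typical integers}

Put
\[
v=\delta/4,\quad\eta=\delta^3/400,\quad P_1=\exp(\LL^{1-2\eta}),\quad P_2=\exp(\LL^{1-\eta}),
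\]
and define
\begin{align*}
\PP_1&=\{D<p\le P_1:\ p\nmid a,\ \lambda(p)^2\le1-2v\},\\
\PP_2&=\{P_1<p\le P_2:\ p\nmid a,\ \lambda(p)^2\le2/\eta\}.
\end{align*}
Let $\sigma_i=\sum_{p\in\PP_i}1/p$, and let $\omega_i(n)$ be the number of $p\in\PP_i$ dividing $n$.

By \eqref{euler}, the primes $p\le P_2$ with $\lambda(p)^2>1-\delta/2$ have reciprocal sum at most $(1-\delta/2)\ell+O(1)$. Those with $\lambda(p)^2>2/\eta$ have reciprocal sum at most $\eta\ell/2+O(1)$. Mertens' theorem now gives $\sigma_1\ge\delta\ell/4$ and $\sigma_2\ge\eta\ell/3$, so that
\begin{equation}\label{sig}
\exp(-v^2\sigma_1/2)\le\LL^{-3\eta},\qquad\exp(-\sigma_2)\le\LL^{-\eta/3}.
\end{equation}

We say that $n$ is \emph{typical} if $\omega_1(n)\ge(1-v)\sigma_1$ and $\omega_2(n)\ge1$. Let $\mathscr{E}_3$ be the set of regular typical integers. Each of these can be written as $\pm pm$ with $p\in\PP_2$, $p\nmid m$ and $\omega_1(m)\ge(1-v)\sigma_1$. For a given $m$ there are $O(x/(m\log P_1))$ choices of $p$, and each has $\lambda(p)^2\ll1$. Hence
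\[
\mathrm{mass}(\mathscr{E}_3)\ll\frac{x}{\log P_1}(1+v)^{-(1-v)\sigma_1}
\sum_{m\le x}\frac{\lambda(m)^2(1+v)^{\omega_1(m)}}{m}.
\]

Let $S_p=\sum_{j\ge0}\lambda(p^j)^2p^{-j}$. For $p\in\PP_1$ the Euler factor of the last sum is
\[
1+(1+v)(S_p-1)\le S_p\exp\big(v(S_p-1)\big),
\]
and $S_p-1\le(1-2v)/p+O(p^{-3/2})$. By \eqref{euler} the sum is therefore $O(L\LL\exp(v(1-2v)\sigma_1))$. Since $v(1-2v)-(1-v)\log(1+v)\le-v^2/2$, we deduce from \eqref{sig} that
\begin{equation}\label{E3}
\mathrm{mass}(\mathscr{E}_3)\ll xL\LL^{2\eta}\exp(-v^2\sigma_1/2)\ll\LL^{-\eta}\Sigma.
\end{equation}

\subsection{Estimating a bilinear sum}

We now need a version of the Bombieri--Vinogradov theorem for convolutions (see Motohashi \cite{M} and \cite[Theorem 0]{BFI}). All the prime factors of our moduli exceed $D$, so no Siegel--Walfisz condition is required.

\begin{lemma}
Let $i\in\{1,2\}$ and $0<\theta\le1$. Suppose that $U,V\ge D$ and $UV=x$. Let $\alpha_k,\beta_m\in[0,B]$ be supported on $1\le k\le2U$ and $1\le m\le V$. Then, with the convention $0^0=1$, we have
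\[
\sum_{k,m}\alpha_k\beta_m(1-\theta)^{\omega_i(km\pm a)}
\ll e^{-\theta\sigma_i}\sum_{k,m}\alpha_k\beta_m+xD^{-1/3}.
\]
\end{lemma}

\begin{proof}
Let $J$ be the least even integer exceeding $10\ell$. Let $\mathscr{R}$ be the set of products of at most $J$ distinct primes from $\PP_i$. Its elements are at most $P_2^J\le x^{1/4}$, and are coprime to $a$. The Bonferroni inequalities give
\[
(1-\theta)^{\omega_i(n)}\le\sum_{r\in\mathscr{R},\ r\mid n}(-\theta)^{\omega(r)}.
\]
We insert this bound, and detect the condition $km\equiv\mp a\pmod r$ by characters modulo $r$.

For a given pair $k,m$ the principal characters contribute $\alpha_k\beta_m$ times
\[
\sum_{\substack{r\in\mathscr{R}\\(r,km)=1}}\frac{(-\theta)^{\omega(r)}}{\varphi(r)}
\le\prod_{\substack{p\in\PP_i\\p\nmid km}}\Big(1-\frac{\theta}{p-1}\Big)+\frac{\ell^{J+1}}{(J+1)!}
\ll e^{-\theta\sigma_i}.
\]
Here we used the Bonferroni inequalities again, the bound $\sum_{p\in\PP_i}1/(p-1)\le\ell$, and the fact that $km$ has $O(\LL)$ prime factors.

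A non-principal character modulo $r$ is induced by a primitive character modulo $r_1$, where $r=r_1r_2$ and $r_1>D$. These characters therefore contribute at most
\[
\sum_{r_2\le x}\frac1{\varphi(r_2)}\sum_{D<r_1\le x^{1/4}}\frac1{\varphi(r_1)}
\sideset{}{^*}\sum_{\chi\,(\mathrm{mod}\ r_1)}
\Big|\sum_{(k,r_2)=1}\alpha_k\chi(k)\Big|\,\Big|\sum_{(m,r_2)=1}\beta_m\chi(m)\Big|.
\]
By Cauchy's inequality and the large sieve \cite[Theorem 7.13]{IK}, the part of the sum over $r_1$ with $R<r_1\le2R$ is
\[
\ll R^{-1}(R^2+U)^{1/2}(R^2+V)^{1/2}B^2x^{1/2}
\ll B^2x\big(Rx^{-1/2}+U^{-1/2}+V^{-1/2}+R^{-1}\big).
\]
For $D\le R\le x^{1/4}$ this is $O(B^2xD^{-1/2})$. Summing over $r_2$ and over dyadic $R$ gives $O(\LL^2B^2xD^{-1/2})$, which is $O(xD^{-1/3})$.
\end{proof}

Let $\mathscr{E}_4$ be the set of regular $n$ which have a prime factor $p\in(D,x/D]$, and for which $n+a$ is not typical. We write $n=\pm pm$, so that $m$ is regular and $\lambda(n)^2=\lambda(p)^2\lambda(m)^2$. The characteristic function of the integers $n'$ which are not typical is at most
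\[
(1-v)^{-(1-v)\sigma_1}(1-v)^{\omega_1(n')}+0^{\omega_2(n')}.
\]

We cover the range of $p$ by $O(\LL)$ disjoint intervals $(U,2U]$ with $D\le U\le x/D$. By positivity we may replace the condition $pm\le x$ by $m\le x/U$, and drop the condition $p\nmid m$. We then apply Lemma 5 with $(i,\theta)=(1,v)$ and $(2,1)$. For $\alpha$ we take the restriction of $\lambda^2$ to the regular primes in $(U,2U]$, and for $\beta$ its restriction to the regular $m\le x/U$. These are admissible by \eqref{B}.

Since $-(1-v)\log(1-v)\le v-v^2/2$, the bounds \eqref{sig} yield
\[
\mathrm{mass}(\mathscr{E}_4)\ll\LL^{-\eta/3}
\sum_{\substack{p>D,\ pm\le2x\\p,\,m\ \mathrm{regular}}}\lambda(p)^2\lambda(m)^2+\LL^2xD^{-1/3}.
\]
The terms with $p\mid m$ contribute $O(B^2x/D)$ to the sum. In the others the summand is $\lambda(pm)^2$, and each integer occurs as $pm$ at most $20\ell+1$ times. Thus
\begin{equation}\label{E4}
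\mathrm{mass}(\mathscr{E}_4)\ll\ell\LL^{-\eta/3}\Sigma.
\end{equation}

\subsection{Deduction of Lemma 4}

Let $\mathscr{E}(a)=\mathscr{E}_1\cup\mathscr{E}_2\cup\mathscr{E}_3\cup\mathscr{E}_4$, and define $\mathscr{E}(-a)$ in the same way with $-a$ in place of $a$. The notions of regular and typical are the same for $a$ and $-a$. By \eqref{E1}, \eqref{E2}, \eqref{E3} and \eqref{E4}, both sets have mass $O(\ell\LL^{-\eta/3}\Sigma)$.

We claim that if $0<|n|,|n+a|\le x$, then $n\in\mathscr{E}(a)$ or $n+a\in\mathscr{E}(-a)$. We may suppose that neither integer lies in $\mathscr{E}_1\cup\mathscr{E}_3$, so that both are regular and neither is typical. If one of them has a prime factor in $(D,x/D]$, then it lies in the corresponding set $\mathscr{E}_4$. If neither has such a factor, then $n\in\mathscr{E}_2$. This proves the claim.

The set of all integers has mass $O(\Sigma)$. Cauchy's inequality therefore gives
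\[
\sum_{0<|n|,|n+a|\le x}|\lambda(n)\lambda(n+a)|
\ll\big(\ell\LL^{-\eta/3}\Sigma\big)^{1/2}\Sigma^{1/2}\ll\LL^{-\eta/7}\Sigma,
\]
and Lemma 4 holds with $c_1=\eta/7$.

\end{document}
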